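\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rmks}{Remarks}[section]
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}\newcommand{\LL}{\mathcal L}
\newcommand{\BB}{\mathcal B}\newcommand{\UU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}\newcommand{\fc}{\mathfrak c}
\newcommand{\MM}{\mathfrak M}\newcommand{\fS}{\mathfrak S}
\newcommand{\bG}{\mathbf G}\newcommand{\bm}{\mathbf m}
\newcommand{\ba}{\mathbf a}\newcommand{\bh}{\mathbf h}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\N}{N}\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Prime Elements with Coordinates on an Algebraic Variety}
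\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction and statement of results}

The primes of a number field are points of a lattice, and the study of their position goes back to Hecke. Let $K$ be a number field of degree $n$ with ring of integers $\OO$. We fix an integral basis, which identifies $\OO$, $K\otimes\R$, $K\otimes\C$ with $\Z^n$, $\R^n$, $\C^n$. We write $|\xi|$ for the size of the largest coordinate of $\xi$, $\N\xi$ for the absolute value of its norm, and $\Lambda(\xi)$ for the von Mangoldt function of the ideal $(\xi)$. A \emph{prime element} will mean an element $\pi\in\OO$ for which $\N\pi$ is a rational prime. Throughout, $f$ is a smooth function with compact support in the part of $\R^n$ where the norm does not vanish. If $\kappa$ is the residue of $\zeta_K(s)$ at $s=1$, then
\[
\sum_{\xi\in\OO}\Lambda(\xi)f(\xi/X)\sim\kappa^{-1}X^n\int f .
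\]

The problem becomes much harder when the coordinates are asked to have arithmetic properties. In $\Z[i]$, E.~Fouvry and H.~Iwaniec [FoIw] made one coordinate a prime. J.~Friedlander and H.~Iwaniec made one coordinate a square [FrIw1], and later made one a prime and the other an almost-prime [FrIw3]. The Gaussian Primes Conjecture of [FrIw3], on primes $p^2+4q^2$, was proved by B.~Green and M.~Sawhney [GS], and N.~Achenjang and K.~Woo [AW] have extended their theorem to any number of linear forms. In higher degree, D.R.~Heath-Brown [HB] made one coordinate vanish in $\Z[\sqrt[3]2]$, and J.~Maynard [Ma] made the last $k$ coordinates in a power basis vanish whenever $n\geqslant4k$.

Each of these conditions concerns the value of a linear form. The next question is whether the coordinates can be tied together by a nonlinear equation. Friedlander and Iwaniec [FrIw2] raised it for quaternions, asking for primes $a^2+b^2+c^2+d^2$ with $ad-bc=1$, and found these under a strong hypothesis on primes in progressions. For number fields we know of no earlier result in which the equation has large rank.

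We answer the question when the degree of the field is large compared with the complexity of the equations. For homogeneous equations the answer needs no assumption on their shape.

\begin{thm}[Prime Points Theorem]\label{PPT}
For every $\delta\geqslant1$ there is an $n_0(\delta)$ with the following property. Let $K$ have degree $n\geqslant n_0(\delta)$, and let $V\subset\C^n$ be an irreducible cone, defined over $\Q$, whose degree and codimension are at most $\delta$. Then the following are equivalent.
\begin{itemize}
\item[\rm(i)] The prime elements lying on $V$ are Zariski dense in $V$.
\item[\rm(ii)] For every $b\geqslant1$, the integer points of $V$ with norm prime to $b$ are Zariski dense in $V$.
\end{itemize}
Moreover, there are a non-empty Zariski open set $U\subset V$ and an integer $b_0>1$ such that, if $b_0\mid b$, $\xi_0\in U\cap\Z^n$, $(\N\xi_0,b)=1$ and $\eps>0$, then for every large integer $X\equiv1\pmod b$ there is a prime element $\pi\in V$ with
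\begin{equation}\label{approx}
\pi\equiv\xi_0\pmod b,\qquad|\pi-X\xi_0|<\eps X .
\end{equation}
\end{thm}

\begin{rmks}
The formulation by Zariski density follows J.~Bourgain, A.~Gamburd and P.~Sarnak [BGS]. The variety may be very singular, and it need not obey the Hasse principle or weak approximation. The theorem finds the primes among its integer points even when nobody can count those points. It matters that $K$ is a field. For the algebra $\Q^n$, where one wants every coordinate to be prime, the corresponding statement is false on the cone $x_1x_2=x_3x_4$.
\end{rmks}

For a nonsingular form only local conditions remain, and the right-hand side may be any integer. Call $m$ \emph{admissible} for a form $G$ if for every $p$ it is the value of $G$ at a unit of $\OO\otimes\Z_p$.

\begin{thm}[Local-Global Theorem]\label{LGT}
Let $G$ be a nonsingular integral form of degree $d\geqslant2$ in the $n$ coordinates, where $n\geqslant9\cdot4^dd^2$. If $G$ takes positive values, then every large admissible $m$ is $G(\pi)$ for some prime element $\pi$. If $G$ takes both signs, then every admissible $m$ is $G(\pi)$ for infinitely many prime elements $\pi$.
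\end{thm}

Both theorems come from an asymptotic formula. Let $\bG=(G_1,\dots,G_r)$ be integral forms of positive degrees $d_1,\dots,d_r$, those of degree one being linearly independent. Put
\[
d=\max d_i,\qquad D=d_1+\dots+d_r .
\]
The \emph{rank} of a form of degree at least two is the codimension in $\C^n$ of the set where its gradient vanishes. The rank of $\bG$ is the largest $\rho\leqslant n$ such that every non-trivial complex linear combination of those $G_i$ having one common degree $\geqslant2$ has rank at least $\rho$.

Fix $b\geqslant1$ and $\xi_0\in\OO$ with $(\N\xi_0,b)=1$. Let $\UU_p$ be the set of units of $\OO\otimes\Z_p$ congruent to $\xi_0$ modulo $b$, with its Haar probability measure. Let $\sigma_p$ be the density on $\Z_p^r$ of the image of this measure under $\bG$, and let $J$ be the density on $\R^r$ of the image of $f(y)\,dy$.

\begin{thm}[Main Theorem]\label{MT}
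Suppose that
\begin{equation}\label{rank}
\rho\geqslant9\cdot4^dD^2 .
\end{equation}
Then the densities $\sigma_p$ and $J$ exist and are continuous, the product $\fS(\bm)=\prod_p\sigma_p(\bm)$ converges absolutely, and for any $A>0$ we have, uniformly in $\bm\in\Z^r$,
\begin{equation}\label{main}
\sum_{\substack{\bG(\xi)=\bm\\ \xi\equiv\xi_0\,(b)}}\Lambda(\xi)f\Bigl(\frac\xi X\Bigr)
=\frac{\fS(\bm)}{\kappa\varphi(b)}\,J\Bigl(\frac{m_1}{X^{d_1}},\dots,\frac{m_r}{X^{d_r}}\Bigr)X^{n-D}+O\bigl(X^{n-D}(\log X)^{-A}\bigr).
\end{equation}
Here $\varphi(b)$ is the number of units of $\OO/b\OO$.
\end{thm}

\begin{rmks}
The primes caught here form a thin set, since there are $O(X^{n-D})$ of them with norm about $X^n$. The uniformity in $\bm$ allows us to sum \eqref{main} against arbitrary weights. Thus some of the $G_i$ may be coordinates, confined to primes, to squares or to any other set, while the remaining ones impose equations.

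As an example, let $K=\Q(\omega)$ with $\omega^n=\omega+1$, and take $G_j=\Tr\xi^j$ for $1\leqslant j\leqslant k$. Here $\rho=n$, and for $n\geqslant k+2$ the unit $\omega$ is a nonsingular common zero. By Lemma \ref{pos} the main term for $\bm=0$ is positive. So, for $n$ large in terms of $k$, there are infinitely many prime elements whose characteristic polynomial has the shape $t^n+a_{k+1}t^{n-k-1}+\dots\pm p$.

Our method is confined to large degree. It does not reach the small-degree successors of the Gaussian Primes Conjecture, such as $p^3+2q^3$ or $p^2+b^4$, nor the problem of [FrIw2]. For the linear equations treated in [Ma], the range found there is much better than \eqref{rank}.
\end{rmks}

Here is the plan of the proof. We use the circle method, so we must save more than $X^D$ in an exponential sum over prime elements. Vaughan's identity leads to bilinear forms with the phase $\theta\cdot\bG(zw)$, the product $zw$ being taken in $K$. We difference in both variables and apply the dichotomy of B.J.~Birch [Bi], treating one degree at a time as T.D.~Browning and Heath-Brown do in [BHB]. The polynomial $G(zw)$ lacks the symmetry required by Davenport's shrinking lemma. We avoid that lemma by taking short shifts along dilated lattices and then doubling the dilation step by step. This occupies Sections 4--7.

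The parallel problem for $\Q^n$, with equations of large rank, was solved by B.~Cook and \'A.~Magyar [CM]. The later approach of S.~Yamagishi [Ya1], [Ya2] by bihomogeneous forms is the closest to ours, and we borrow a dimension count from it. In Sections 11 and 12 we remove the rank condition by the regularization process of W.M.~Schmidt [Sc]. That process produces linear forms, and it is because $K$ is a field that these can be given arbitrary values.

We abbreviate the three theorems as PPT, LGT and MT, and we put $L=\log X$. Constants may depend on $K$, its basis, $\bG$, $f$, $b$ and the exponents of $L$, but not on $\theta$ or $\bm$. Some of them are ineffective.

\section{Interlude: a case of moderate degree}

For a quadratic form, LGT asks for $n\geqslant576$. Much less is needed when the form respects the multiplication of the field. The Appendix contains a short proof of the following result.

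\begin{prop}\label{trace}
For $G(\xi)=\Tr\xi^2$, the conclusions of MT and LGT hold as soon as $n\geqslant17$.
\end{prop}

In particular, in a totally real field of degree at least $17$, every large admissible integer is the sum of the squares of the conjugates of a prime element.

\section{The exponential sum}

For $\theta\in(\R/\Z)^r$ put
\[
\phi(\xi)=1_{\xi\equiv\xi_0\,(b)}\,f(\xi/X)\,e(\theta\cdot\bG(\xi)),\qquad S(\theta)=\sum_{\xi\in\OO}\Lambda(\xi)\phi(\xi).
\]
On the support of $\phi$ all conjugates of $\xi$ have order $X$, so each ideal is generated by $O(1)$ such $\xi$. The left side of \eqref{main} equals
\begin{equation}\label{circle}
\int S(\theta)e(-\theta\cdot\bm)\,d\theta .
\end{equation}
We write $\|\cdot\|$ for the distance to the nearest integer or integer vector. For $Q\geqslant1$ let $\MM(Q)$ be the set of $\theta$ for which some positive integer $q\leqslant Q$ satisfies $\|q\theta_i\|\leqslant QX^{-d_i}$ for all $i$. Then
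\begin{equation}\label{meas}
\operatorname{meas}\MM(Q)\ll Q^{r+1}X^{-D}.
\end{equation}

\begin{prop}\label{weyl}
Assume \eqref{rank}. There are constants $\sigma>2D$ and $C$ such that, for $1\leqslant Q\leqslant X^{1/2}$ and $\theta\notin\MM(Q)$,
\[
S(\theta)\ll X^nL^CQ^{-\sigma}.
\]
\end{prop}

\section{Sums over primes}

Fix integral ideals $\fc$ representing the ideal classes, and fix $\Z$-bases of each $\fc$ and $\fc^{-1}$. For every non-zero integral ideal $\fa$ we choose $\fc$ and $z$ with $\fa\fc=(z)$. By the unit theorem we can arrange that all conjugates of $z$ have order $(\N\fa)^{1/n}$. Then $z\in\fc$, and the elements of $\fa$ are the products $\xi=zw$ with $w\in\fc^{-1}$. The complementary divisor $(\xi)\fa^{-1}=w\fc$ does not involve $z$.

Let $2\leqslant H\leqslant X^{1/4}$. Two kinds of sums will occur, and in both we put $W=X/Z$. The \emph{linear sums} are
\begin{equation}\label{lin}
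\LL=\LL(z)=\sum_{w\in\fc^{-1}}\phi(zw),\qquad Z=(\N\fa)^{1/n}\leqslant H .
\end{equation}
The \emph{bilinear forms} are
\begin{equation}\label{bil}
\BB=\sum_{z\in\fc}\ \sum_{w\in\fc^{-1}}\alpha(z)\beta(w)\phi(zw),\qquad H\leqslant Z\ll X^{1/2},
\end{equation}
where $|\alpha|,|\beta|\leqslant1$, and $\alpha$ is supported on those $z$ whose conjugates all have order $Z$. In either case $|w|\ll W$ and $W\gg X^{1/2}$.

Write $\mu=\mu_1+\mu_2$ and $\Lambda=\Lambda_1+\Lambda_2$ for the functions on ideals, the first parts being supported on norms at most $H^n$ and the second parts on larger norms. On the ideals in question Vaughan's identity reads
\[
\Lambda=\mu_1*\log\N-(\mu_1*\Lambda_1)*1+\mu_2*(\Lambda_2*1).
\]
Both bracketed convolutions are bounded by $\log\N$.

The first term yields linear sums, because
\[
\log(\N\xi/\N\fa)=\log(X^n/\N\fa)+\log\N(\xi/X)
\]
and the last summand can be absorbed into $f$. The second term yields linear sums when the first factor has norm at most $H^n$. Otherwise that norm lies between $H^n$ and $H^{2n}\leqslant X^{n/2}$, and we obtain bilinear forms. In the third term both factors have norm exceeding $H^n$. We let $\fa$ be the first factor if its norm is at most $X^{n/2}$, and the second factor if not. After a dyadic division of the bilinear forms we arrive at
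\begin{equation}\label{vaughan}
S(\theta)\ll L\sum_{\N\fa\leqslant H^n}\bigl(|\LL(z)|+|\LL'(z)|\bigr)+L^2\sup|\BB| ,
\end{equation}
where $\LL'$ is $\LL$ with $f\log\N$ in place of $f$. We shall not distinguish $\LL'$ from $\LL$. A number in the unit disc is the mean of two numbers on the unit circle, so we may also assume that $|\beta(w)|=1$ for all $w$.

\section{Differencing}

Let $r_j$ be the number of forms of degree $j$. We say that $\theta$ has the property $P(j,Q)$ if there is a positive integer $q\leqslant Q$ with
\begin{equation}\label{P}
\|q\theta_i\|\leqslant QX^{-d_i}\quad\text{whenever }d_i>j .
\end{equation}
Thus $P(d,1)$ always holds, and $P(0,Q)$ means that $\theta\in\MM(Q)$. Let $E$ stand for $W^{-n}|\LL|$ or for $X^{-n}|\BB|$, and put
\[
\lambda=2^{1-2d}\bigl(\tfrac12\rho-r+1\bigr).
\]
By \eqref{rank} we have $\lambda>8D^2$.

\begin{prop}\label{descent}
There are constants $C_0$, $H_0$ with the following property. Let $H\geqslant H_0$, $1\leqslant j\leqslant d$ and $QH^{4jr_j}\leqslant X^{1/2}$. If $E>C_0H^{-\lambda}$ for one of the sums \eqref{lin}, \eqref{bil}, then $P(j,Q)$ implies $P(j-1,QH^{4jr_j})$.
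\end{prop}

This gives Proposition \ref{weyl}. Indeed, suppose $\theta\notin\MM(Q)$ and take $H=Q^{1/(4D)}$. If $H<H_0$ the trivial bound suffices. Otherwise every $E$ is at most $C_0H^{-\lambda}$, or else the steps $j=d,\dots,1$ would lead from $P(d,1)$ to $P(0,H^{4D})$. Since $W^n=X^n/\N\fa$ in the linear sums, \eqref{vaughan} gives $S(\theta)\ll X^nL^2H^{-\lambda}$. Hence $\sigma=\lambda/(4D)$ will do.

We now begin the proof of Proposition \ref{descent}, assuming as we may that $r_j\geqslant1$. By \eqref{P} we can write
\[
\phi(\xi)=\chi(\xi)\,u(\xi/X)\,e\Bigl(\sum_{d_i\leqslant j}\theta_iG_i(\xi)\Bigr).
\]
Here $|\chi|\leqslant1$ and $\chi$ has period $bq$, while $u$ has the same support as $f$ and has derivatives of order $k$ bounded by $O((Q/q)^k)$.

Suppose a function $\Phi$ on a lattice is supported in a box with $O(Y)$ points, and let $\mathcal H$ be a finite set of shifts lying in a box of comparable sides. We write $\sum\Phi(y)$ as the mean of $\sum\Phi(y+h)$ over $h\in\mathcal H$. Cauchy's inequality then gives
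\begin{equation}\label{vdc}
\Bigl|\frac1Y\sum_y\Phi(y)\Bigr|^2\ll\frac1{|\mathcal H|^2}\sum_{h,h'\in\mathcal H}\Bigl|\frac1Y\sum_y\Phi(y+h-h')\overline{\Phi(y)}\Bigr| .
\end{equation}
We apply \eqref{vdc} $s$ times. At the $k$-th step we shift one of the variables $z$, $w$, using $\mathcal H=t_k\{1,\dots,[H]\}^n$ with $t_k$ a power of $2$.
\begin{itemize}
\item For $\BB$ we take $s=2j-1$. The first $j$ steps shift $z$, with $1\leqslant t_k\leqslant Z/H$. The others shift $w$, with $1\leqslant t_k\leqslant W/H$.
\item For $\LL$ we take $s=j-1$. All steps shift $w$, with $1\leqslant t_k\leqslant W/H$.
\end{itemize}
The product $t=t_1\cdots t_s$ can be any of the numbers $1,2,4,\dots,T$, where in both cases
\begin{equation}\label{T}
TW\gg X^jH^{1-2j}.
\end{equation}
For $\LL$ this uses $Z\leqslant H$. The differences which occur are $t_kh_k$ with $|h_k|\leqslant H$, and each tuple $\bh=(h_1,\dots,h_s)$ has weight $O(H^{-sn})$.

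Fix $\bh$ and $z$, and consider the differenced summand as a function of $w$. The coefficients $\beta$ have gone, since a shift of $z$ pairs each of them with its conjugate. The forms of degree below $j$ contribute a constant. A form $G_i$ of degree $j$ contributes a constant plus $tM_i(\bh)\cdot w$, where $M_i(\bh)\cdot w$ is the $s$-fold derivative of $G_i(zw)$ in the directions $h_1,\dots,h_s$. The polynomial $G_i(zw)$ has integer coefficients in the coordinates of $z$ and $w$. Hence, using $Z\leqslant H$ again for $\LL$,
\begin{equation}\label{Msize}
M_i(\bh)\in\Z^n,\qquad|M_i(\bh)|\ll H^{2j-1}.
\end{equation}
Up to a bounded factor, the sum over $w$ is therefore
\[
\Sigma=\sum_w\tilde\chi(w)\tilde u(w)e(\gamma\cdot w),\qquad\gamma=t\sum_{d_i=j}\theta_iM_i(\bh).
\]
Here $\tilde\chi$ is bounded and has period $bq$. The function $\tilde u$ is supported in $|w|\ll W$, and its derivatives of order $k$ are $O((Q/qW)^k)$.

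Translating one coordinate of $w$ by $bq$ leaves $\tilde\chi$ unchanged. Summing by parts $n$ times with this step we get
\[
\|bq\gamma\|^n\,|\Sigma|\ll W^n(Q/W)^n .
\]
Thus $\Sigma\ll W^nH^{-n}$ unless
\begin{equation}\label{small}
\Bigl\|bqt\sum_{d_i=j}\theta_iM_i(\bh)\Bigr\|\leqslant\frac{HQ}W .
\end{equation}
We conclude that, for each $t=1,2,4,\dots,T$,
\begin{equation}\label{count}
E^{2^s}\ll H^{-n}+H^{-sn}\,\#\{\bh:\ |h_k|\leqslant H,\ \eqref{small}\text{ holds}\}.
\end{equation}
When $s=0$ there is just one, empty, tuple $\bh$.

\section{The degenerate shifts}

We call $\bh$ \emph{degenerate} if the $r_j$ vectors $M_i(\bh)$ are linearly dependent.

\begin{lem}\label{degen}
The number of degenerate integer tuples with all $|h_k|\leqslant H$ is $O(H^{sn-\rho/2+r-1})$. For $\LL(z)$ this holds uniformly in $z$.
\end{lem}

\begin{proof}
First let $j=1$. A dependence gives a non-zero rational linear form which vanishes on $zK$ in the case of $\LL$, and on $h_1K$ in the case of $\BB$. As $K$ is a field, the first is impossible and the second forces $h_1=0$.

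Now let $j\geqslant2$. Fix a non-zero $c\in\C^{r_j}$ and put $G=\sum c_iG_i$. Let $Y_c\subset\C^{sn}$ be the cone on which $\sum c_iM_i(\bh)=0$. We claim that $Y_c$ has codimension at least $\rho/2$. Every component of a cone contains the origin, so it is enough to find a linear subspace $\Delta$ in which $Y_c\cap\Delta$ has codimension at least $\rho/2$.

For $\LL$ let $\Delta$ be given by $h_1=\dots=h_s=w$. There the equations say that the gradient of $w\mapsto G(zw)$ vanishes. Since $z$ is invertible, the codimension is at least $\rho$.

For $\BB$ let $\Delta$ be given by $h_1=\dots=h_j=z$ and $h_{j+1}=\dots=h_s=w$. The count which follows is essentially that of [Ya1]. In the coordinates supplied by the embeddings of $K$, multiplication is coordinatewise, and the equations become
\[
z_l\,(\partial_lG)(zw)=0,\qquad1\leqslant l\leqslant n .
\]
Consider the solutions for which $z_l\neq0$ exactly when $l\in I$, where $|I|=k$. Then $\xi=zw$ lies in the cone
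\[
\{\xi\in\C^I:\ \partial_lG(\xi)=0\text{ for }l\in I\}.
\]
This cone has dimension at most $k$. It also has dimension at most $(n-\rho)+(n-k)$, because $n-k$ further equations make the whole gradient vanish. Taking the mean, its dimension is at most $n-\rho/2$. Given $\xi$, the pair $(z,w)$ has $n$ free parameters, namely $z_l$ for $l\in I$ and $w_l$ for $l\notin I$. Hence $\dim(Y_c\cap\Delta)\leqslant2n-\rho/2$, and the claim follows.

Since $c$ matters only up to a scalar, the degenerate tuples form an algebraic set of dimension at most $sn-\rho/2+r-1$. It is defined by boundedly many minors of bounded degree. The trivial bound for the integer points on such a set is independent of the coefficients, and it gives the lemma.
\end{proof}

\section{Doubling the step}

If every tuple counted in \eqref{count} were degenerate, Lemma \ref{degen} would give $E\ll H^{-\lambda}$, because $s\leqslant2d-1$. For large $C_0$ this is contrary to our assumption. So for each $t=1,2,4,\dots,T$ there is a non-degenerate $\bh$ satisfying \eqref{small}.

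Let $q_t$ be the absolute value of a non-zero minor of order $r_j$ of the vectors $M_i(\bh)$, and put $R=H^{(2j-1)r_j}$. By \eqref{Msize} and Cramer's rule there is a constant $C_1$ such that
\begin{equation}\label{cramer}
q_t\leqslant C_1R,\qquad\|q_t\,t\,bq\theta_i\|\leqslant\eta=C_1RH^{2-2j}Q/W\quad\text{whenever }d_i=j .
\end{equation}
We have $R^2Q\leqslant X^{1/2}H^{-2}$ and $W\gg X^{1/2}$. Therefore $3C_1R\eta<1$ if $H_0$ is large.

Fix $i$ with $d_i=j$, put $y=bq\theta_i$, and let $a_t$ be the integer nearest to $q_tty$. For $t<T$ we have
\[
|2a_tq_{2t}-a_{2t}q_t|\leqslant(2q_{2t}+q_t)\eta<1 ,
\]
so $a_{2t}/q_{2t}=2a_t/q_t$. It follows that $a_T/q_T=Ta_1/q_1$, and hence $|y-a_1/q_1|\leqslant\eta/T$.

Put $q^*=q_1bq$, so that $q^*\ll RQ$. By \eqref{T} and \eqref{P},
\[
\|q^*\theta_i\|\ll R\eta/T\ll R^2HQX^{-j}\quad\text{if }d_i=j,\qquad
\|q^*\theta_i\|\ll RQX^{-d_i}\quad\text{if }d_i>j .
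\]
Since $R^2H\leqslant H^{4jr_j-1}$, there is a spare factor $H$ to absorb the constants. Thus $q^*$ establishes $P(j-1,QH^{4jr_j})$. This proves Proposition \ref{descent}, and with it Proposition \ref{weyl}.

\section{Small moduli}

We need the Siegel--Walfisz theorem for prime elements, which is due to T.~Mitsui [Mi]; see also W.~Kai [Ka]. It is stated there for sharply defined regions. Cutting the support of $f$ into small cells puts it in the following form.

\begin{lem}\label{mitsui}
Let $A,B>0$ and $q\leqslant L^B$, and let $\nu$ be a unit modulo $q$. Let $u$ be a smooth function supported in the support of $f$, which is bounded by $L^B$ together with its first derivatives. Then
\[
\sum_{\xi\equiv\nu\,(q)}\Lambda(\xi)u(\xi/X)=\frac{X^n}{\kappa\varphi(q)}\int u+O(X^nL^{-A}).
\]
\end{lem}

Let $\ba/q\in(\Q/\Z)^r$ be in lowest terms. Let $c(\ba/q)$ be the mean of $e(\ba\cdot\bG(\nu)/q)$ over the units $\nu$ modulo $bq$ with $\nu\equiv\xi_0\pmod b$, and put
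\[
I(\gamma)=\int f(y)e(\gamma\cdot\bG(y))\,dy .
\]
We split $S(\theta)$ into classes modulo $bq$, those which are not units being negligible. For any $A$ and $B$, Lemma \ref{mitsui} gives
\begin{equation}\label{major}
S(\theta)=\frac{X^n}{\kappa\varphi(b)}\,c(\ba/q)I(\gamma)+O(X^nL^{-A}),
\end{equation}
provided that $\theta_i=a_i/q+\gamma_iX^{-d_i}$ and that $P=q\max(1,|\gamma|)$ is at most $L^B$.

Since $\sigma>2D\geqslant r+1$, we can fix $\tau$ with $r+1<\tau<\sigma$.

\begin{lem}\label{decay}
We have $c(\ba/q)\ll q^{-\tau}$ and $I(\gamma)\ll\max(1,|\gamma|)^{-\tau}$.
\end{lem}

\begin{proof}
Fix $B>C/(\sigma-\tau)$. Given $\ba/q$ and $\gamma$ with $P$ large, choose $X$ so that $L^B=P$, and define $\theta$ as above. Then $X>P^3$. If $\theta$ belonged to $\MM(P/2)$, the approximating rational point would have to be $\ba/q$, and this would force $P\leqslant P/2$. Hence Proposition \ref{weyl} applies with $Q=P/2$. Comparing it with \eqref{major} we find
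\[
c(\ba/q)I(\gamma)\ll P^{-\tau}.
\]
For the second bound take $q=1$. For the first take $\gamma=0$ and any $f$ with non-zero integral.
\end{proof}

\section{Proof of MT. Conclusion}

We return to \eqref{circle} and put $Q_0=L^B$. By Proposition \ref{weyl}, the complement of $\MM(X^{1/2})$ contributes $O(X^{n-\sigma/2}L^C)$, which is acceptable because $\sigma>2D$. For $Q_0\leqslant Q\leqslant X^{1/2}$, the set $\MM(2Q)\setminus\MM(Q)$ contributes
\[
O\bigl(X^{n-D}L^CQ^{r+1-\sigma}\bigr)
\]
by \eqref{meas}. The sum of these over dyadic $Q$ is acceptable if $B$ is large.

The set $\MM(Q_0)$ is the disjoint union, over reduced $\ba/q$, of the boxes $P\leqslant Q_0$. There we insert \eqref{major}, with an exponent so large that its error is acceptable, and then we drop the condition $P\leqslant Q_0$. By Lemma \ref{decay} this costs $O(X^{n-D}Q_0^{r+1-\tau})$. We are left with
\[
\frac{X^{n-D}}{\kappa\varphi(b)}\ \sum_{\ba/q}c(\ba/q)e(-\ba\cdot\bm/q)\ \int I(\gamma)e\Bigl(-\sum_i\gamma_im_iX^{-d_i}\Bigr)d\gamma .
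\]

The function $I$ is the Fourier transform of the image of $f(y)\,dy$, and it is integrable. So $J$ exists, is continuous, and is given by the last integral. In the same way the numbers $c(\ba/p^k)$ are the Fourier coefficients of the image of the measure on $\UU_p$. They are summable, so $\sigma_p$ exists, is continuous, and satisfies
\begin{equation}\label{sigma}
\sigma_p(\bm)=\sum_{\ba/p^k}c(\ba/p^k)e(-\ba\cdot\bm/p^k)=1+O(p^{r-\tau}).
\end{equation}
By the Chinese remainder theorem the sum over $\ba/q$ is the product of these. This completes the proof of MT.

\medskip
We record what is needed in order to produce primes. A point is called nonsingular for $\bG$ if the gradients of $G_1,\dots,G_r$ are linearly independent there.

\begin{lem}\label{pos}
\begin{itemize}
\item[\rm(a)] There is a $p_0\geqslant2$, depending only on $K$ and $\bG$, such that the product of $\sigma_p(\bm)$ over $p>p_0$, $p\nmid b$ is at least $\frac12$ for all $\bm$ and $b$.
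\item[\rm(b)] If $\xi\in\UU_p$ is nonsingular, then $\sigma_p(\bG(\xi))>0$. If $y\in\R^n$ is nonsingular, $f\geqslant0$ and $f(y)>0$, then $J(\bG(y))>0$.
\item[\rm(c)] The $\xi$ which are not prime elements contribute $o(X^{n-D})$ to \eqref{main}.
\end{itemize}
\end{lem}

\begin{proof}
For $p\nmid b$ the density $\sigma_p$ is the same as for $b=1$, so (a) follows from \eqref{sigma}. Part (b) follows from the implicit function theorem in a small neighbourhood of the given point, the rest of the measure being non-negative. In (c) the norm is a proper prime power, so the contribution is $O(X^{n/2}L)$, and $D<n/2$.
\end{proof}

\section{Derivation of LGT}

Here $r=1$, $\rho=n$, and we take $b=1$. Every non-zero point is nonsingular. So $\sigma_p$ is continuous and positive on the compact set $G(\UU_p)$. Together with Lemma \ref{pos}(a), this shows that $\fS(m)\gg1$ uniformly for admissible $m$.

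If $G$ takes positive values, choose $y$ with $G(y)=1$ and $\N y\neq0$. Take $f\geqslant0$ with $f(y)>0$, and apply MT with $X=m^{1/d}$.

If $G$ takes both signs, its non-zero real zeros form a non-empty manifold of dimension $n-1$. The form $G$ is irreducible and not linear, whereas the norm is a product of linear forms. Hence some real zero $y$ has $\N y\neq0$. Choose $f$ as before, fix $m$ and let $X\to\infty$. Then $J(mX^{-d})\to J(0)>0$. In both cases Lemma \ref{pos}(c) finishes the proof.

\section{Raising the rank}

We need one fact from algebra. T.~Ananyan and M.~Hochster [AH, Theorem A] showed that over an algebraically closed field a form of bounded degree and rank is a sum of boundedly many products of forms of lower degree. A.~Lampert and T.~Ziegler [LZ] showed that the number of products needed over $\Q$ is bounded in terms of the degree and the number needed over $\overline\Q$. Together these give the following.

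\begin{lem}\label{strength}
There is a function $h(d,\rho)$, independent of the number of variables, such that every rational form of degree between $2$ and $d$ and of rank at most $\rho$ is a sum of at most $h(d,\rho)$ products of two rational forms of lower degree.
\end{lem}

\begin{lem}\label{regular}
Let $F_1,\dots,F_s$ be rational forms of positive degrees at most $\delta$. There are integral forms $G_1,\dots,G_r$ of degrees at most $\delta$, with $1\leqslant r\leqslant r_0(\delta,s)$, having the following properties. Each $F_i$ is a polynomial in $G_1,\dots,G_r$. The linear forms among the $G_i$ are linearly independent. Every non-trivial complex combination of those of one degree $\geqslant2$ has rank at least $\rho_r=9\cdot4^\delta(\delta r)^2$.
\end{lem}

\begin{proof}
We start from the $F_i$ together with one coordinate, and we discard redundant linear forms whenever they appear.

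Suppose the current system has $r$ forms and fails the rank condition in degree $j$. The vectors $c\in\C^{r_j}$ giving combinations of rank below $\rho_r$ form a non-zero cone, which is stable under all automorphisms of $\C$. Its linear span is therefore defined over $\Q$. So some non-zero rational vector is a sum of at most $r$ vectors of the cone. Rank is subadditive, hence this vector gives a rational combination $G$ of rank below $r\rho_r$.

We decompose $G$ by Lemma \ref{strength}, delete one of the forms which occur in $G$, and adjoin all the factors. The old forms are polynomials in the new ones. The vector $(r_\delta,\dots,r_1)$ has decreased in lexicographic order, and for a given old vector there are only finitely many possible new ones. By induction along this well-ordering, the process stops with $r$ bounded in terms of $\delta$ and $s$. Finally we clear denominators.
\end{proof}

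\section{Derivation of PPT}

We may take $\delta$ to be an integer. The cone $V$ is the common zero set of the forms of degree $\delta$ which vanish on it (see [He, Proposition 3]), and the space of these forms has a rational basis. Let $s\leqslant\delta$ be the codimension of $V$. Then $V$ is a component of the zero set of $s$ sufficiently general rational members $F_1,\dots,F_s$ of that space.

Let $\bG$ be the system given by Lemma \ref{regular}. We choose $n_0(\delta)$ to be at least $\rho_r$ for every $r$ that can occur. Then $\bG$ has rank $\rho\geqslant\rho_r$, so MT applies to it.

We first show that $\bG$ is nonsingular at most points of $V$. Fix a non-zero $c\in\C^r$, and let $j$ be the largest degree of a form with $c_i\neq0$. If $j=1$, the equation $\sum c_i\nabla G_i=0$ has no solution. If $j\geqslant2$, the points at infinity of its solution set annihilate the gradient of $\sum_{d_i=j}c_iG_i$, so that set has dimension at most $n-\rho$. Letting $c$ vary, we see that the singular points of $\bG$ form a set of codimension at least $\rho-r+1>\delta$. This set cannot contain $V$.

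Let $U$ consist of the points of $V$ which are nonsingular for $\bG$ and lie on no other component of $F_1=\dots=F_s=0$. Let $b_0$ be the product of the primes $p\leqslant p_0$.

Now take $b$, $\xi_0$, $\eps$ as in the theorem. Choose $f\geqslant0$ with $f(\xi_0)>0$, supported within distance less than $\eps$ of $\xi_0$ and away from the other components. For an integer $X\equiv1\pmod b$ we apply MT with
\[
\bm=\bG(X\xi_0).
\]
The real density is $J(\bG(\xi_0))$, which is positive. If $p\mid b$, multiplication by $X$ preserves $\UU_p$ and its measure, and it multiplies each $G_i$ by a $p$-adic unit. Hence
\[
\sigma_p(\bm)=\sigma_p(\bG(\xi_0))>0 .
\]
The remaining primes contribute a factor at least $\frac12$. So the main term is $\gg X^{n-D}$, and for large $X$ there is a prime element $\pi$ satisfying \eqref{approx}, with $f(\pi/X)>0$ and $\bG(\pi)=\bG(X\xi_0)$. The $F_i$ are polynomials in the $G_i$, so $F_i(\pi)=F_i(X\xi_0)=0$. By the choice of $f$ it follows that $\pi\in V$.

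Assume (ii), and let $F$ be a polynomial which does not vanish identically on $V$. Let $F^*$ be the highest homogeneous part of $F$ which does not vanish identically on $V$. By (ii) we can choose $\xi_0\in U\cap\Z^n$ with $(\N\xi_0,b_0)=1$ and $F^*(\xi_0)\neq0$. For small $\eps$ and large $X$, the prime element in \eqref{approx} has $F(\pi)\neq0$. This proves (i).

Conversely, the prime elements whose norm divides $b$ lie on finitely many hypersurfaces which miss the origin. None of these contains $V$, so (i) implies (ii). The proof of PPT is complete.

\appendix
\section*{Appendix}
\addcontentsline{toc}{section}{Appendix}

Here we prove Proposition \ref{trace}. Sections 8--10 used \eqref{rank} only through Proposition \ref{weyl} and the inequality $D<n/2$. It is therefore enough to prove Proposition \ref{weyl} for $G=\Tr\xi^2$ with $\sigma=0.245n$, which exceeds $2D=4$ when $n\geqslant17$. The constant $C$ below may change from line to line.

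\begin{proof}
Let $\theta\notin\MM(Q)$ with $4\leqslant Q\leqslant X^{1/2}$. By Dirichlet's theorem there is a reduced fraction $a/q$ with $|\theta-a/q|\leqslant q^{-2}$ and $Q<q\leqslant X^2/Q$. We use \eqref{vaughan} with $H=Q^{1/2}$.

Let $e_1,\dots,e_n$ be the basis of $\fc^{-1}$, and for $t\in\fc$ put
\[
F(t)=\prod_l\min\Bigl(1,\frac1{W\|2b\theta\Tr(te_l)\|}\Bigr).
\]
The integers $\Tr(te_l)$ determine $t$. Put $Y=Z^2W$, so that $YW=X^2$ and $Y\geqslant W\gg Q$. The familiar estimate in one variable gives
\[
\sum_{|t|\ll Y}F(t)\ll\Bigl(\frac Yq+1\Bigr)^n\Bigl(1+\frac{qL}W\Bigr)^n\ll Y^nL^nQ^{-n}.
\]
Let $\nu(t)$ be the number of ways of writing $t\neq0$ as $z_1z_2h$ with $z_1,z_2\in\fc$ and $h\in\fc^{-1}$, all of size $O(X)$. An ideal has $O(L^n)$ generators of size $O(X^2)$. Hence $\nu(t)\ll L^C\tau_3(t\fc^{-1})$, where $\tau_3$ is the ternary divisor function on ideals, and the sum of $\nu(t)^{100}$ over $0<|t|\ll Y$ is $O(Y^nL^C)$. By H\"older's inequality,
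\begin{equation}
\sum_{0<|t|\ll Y}\nu(t)F(t)\ll Y^nL^CQ^{-0.99n}.\tag{A1}
\end{equation}

Let $g\in\fc^2$. Consider a sum $\Sigma$ of $e(\theta\Tr(gw^2))$ over $|w|\ll W$, with a weight which is the product of a function of period $b$ and a function smooth on the scale $W$. Squaring, and then summing by parts at most once in each coordinate, we get
\begin{equation}
|\Sigma|^2\ll W^n\sum_{|h|\ll W}F(gh).\tag{A2}
\end{equation}

For the linear sums in a dyadic range $Z\leqslant H$ we take $g=z^2$. Cauchy's inequality, (A1) and (A2) give
\[
\Bigl(\sum_z|\LL(z)|\Bigr)^2\ll X^n\bigl(Z^n+Y^nL^CQ^{-0.99n}\bigr)\ll X^{2n}L^CQ^{-0.49n},
\]
the term $Z^n$ coming from $h=0$.

For the bilinear forms Cauchy's inequality gives
\[
|\BB|^2\ll W^n\sum_{z,z'}\Bigl|\sum_w\phi(zw)\overline{\phi(z'w)}\Bigr| .
\]
The terms $z'=\pm z$ contribute $O(X^{2n}Z^{-n})$, and $Z^{-n}\leqslant Q^{-n/2}$. To the other terms we apply Cauchy's inequality once more, followed by (A2) with $g=(z-z')(z+z')$. They contribute
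\[
\ll X^n\bigl(W^nZ^{2n}+W^nY^nL^CQ^{-0.99n}\bigr)^{1/2}\ll X^{2n}L^CQ^{-0.49n}.
\]
Inserting these bounds in \eqref{vaughan} we obtain $S(\theta)\ll X^nL^CQ^{-0.245n}$.
\end{proof}

\end{document}
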